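\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref,fullpage,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\title{Four-manifolds dominated by products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closed oriented four-manifolds that are dominated by products, i.e.\ that receive a map of non-zero degree from a product of two manifolds of positive dimensions. They are the rationally inessential manifolds, together with three further families, modelled on products of a circle and a three-manifold, on products of two surfaces, and on symmetric squares of surfaces.

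We also determine the four-manifolds dominated by products of two surfaces. This answers a question of Gromov for fundamental classes of degree four, and yields a structure theorem for the fundamental groups of algebraic surfaces dominated by products of curves.
\end{abstract}

\maketitle

\section{Motivation}

Manifolds will be closed, connected and oriented. One says that $X$ \textbf{dominates} $N$ if the two have the same dimension and some map $X\to N$ has non-zero degree. Gromov asked which homology classes of even degree can be represented, up to multiples, by products of surfaces \cite[Page 304]{Gro--99}. Kotschick and L\"oh showed that many fundamental classes are not represented by any product \cite{KoL--09}. The resulting question is the point of departure of the paper \cite{HaK--16} by de la Harpe and Kotschick.

\begin{ques}\label{question}
Which manifolds are dominated by a product $X_1\times X_2$ of manifolds of positive dimensions?
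\end{ques}

Among surfaces, these are the sphere and the torus. Among three-manifolds, they are the ones finitely covered by the product of a surface and a circle, or by a connected sum of copies of $S^2\times S^1$, as shown by Kotschick and Neofytidis \cite{KoN--13}. To go further we need a notion due to Gromov.

\begin{defn}
Let $N$ be an $n$-manifold, $\Gamma$ its fundamental group, and $c\colon N\to B\Gamma$ the classifying map. Put $\mu_N=c_*[N]\in H_n(\Gamma;\Q)$. We call $N$ \textbf{rationally essential} if $\mu_N\ne0$, and \textbf{rationally inessential} otherwise.
\end{defn}

If a rationally essential manifold is dominated by a product, then its fundamental group is \textbf{presentable by a product}: it has two commuting infinite subgroups which generate a subgroup of finite index \cite{KoL--09}. This necessary condition is studied in \cite{KoL--13,HaK--16}; see also the survey \cite{Har--16}. In dimension four, Question \ref{question} has been answered for manifolds with finite fundamental group \cite{KoL--09,Neo--14}, for surface bundles over surfaces \cite{KoL--09}, and for aspherical geometric manifolds \cite{Neo--18}.

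We give the answer for all four-manifolds. It involves one family that is easy to overlook.

\begin{exe}\label{symsq}
The symmetric square $\Sym^2\Sigma_g$ of the surface of genus $g\ge2$ is a four-manifold with fundamental group $\Z^{2g}$; see \cite{Mac--62}. The quotient map from $\Sigma_g\times\Sigma_g$ has degree two and is surjective on fundamental groups. The image of $[\Sigma_g\times\Sigma_g]$ in $H_4(\Z^{2g};\Q)=\Lambda^4\Q^{2g}$ is $\omega\wedge\omega$, where $\omega=\sum_i a_i\wedge b_i$ is the image of $[\Sigma_g]$.
\end{exe}

\begin{defn}
A four-manifold is of \textbf{symmetric square type} if it has a finite cover $N'$ with $\pi_1(N')\cong\Z^{2g}$, $g\ge3$, such that $\mu_{N'}$ is a non-zero multiple of $\omega\wedge\omega$ for some non-degenerate $\omega\in\Lambda^2\Q^{2g}$.
\end{defn}

A \textbf{surface group} is the fundamental group of $\Sigma_g$ for some $g\ge1$, and $F_k$ is the free group of rank $k\ge0$.

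\begin{thm}\label{main}
A four-manifold $N$ with fundamental group $\Gamma$ is dominated by a product if and only if one of the following holds:
\begin{enumerate}[noitemsep,label=(\arabic*)]
\item\label{c1} $N$ is rationally inessential;
\item\label{c2} $\Gamma$ is virtually of the form $\Z\times G$, and $\chi(N)=0$;
\item\label{c3} $N$ is rationally essential, and $\Gamma$ is virtually a product of two surface groups;
\item\label{c4} $N$ is of symmetric square type.
\end{enumerate}
It is dominated by a product $S^1\times Y$ if and only if \ref{c1} or \ref{c2} holds.
\end{thm}

Gromov's original question has an equally explicit answer.

\begin{thm}\label{surfaces}
A four-manifold $N$ with fundamental group $\Gamma$ is dominated by a product of two surfaces if and only if it satisfies \ref{c3}, \ref{c4}, or
\begin{enumerate}[noitemsep,label=(\arabic*),start=5]
\item\label{c5} $N$ is rationally inessential, and $\Gamma$ is virtually a free abelian group, a product $F_k\times F_\ell$, or a surface group.
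\end{enumerate}
\end{thm}

The manifold $N$ need not be smoothable. Homology and cohomology have rational coefficients unless others are indicated.

\subsection*{Overview}
A product of dimension four has either a circle factor or two surface factors. Sections \ref{s:circle} and \ref{s:surf} treat these two cases, and show that the conditions above are necessary. The main point is that a dominant map is injective on the second cohomology of $\Gamma$ with arbitrary rational local coefficients. Together with theorems of Bowditch and Dunwoody, this leaves only products of free abelian, free and surface groups as candidates for Theorem \ref{surfaces}.

In Section \ref{s:post} we reduce the existence of dominant maps to a problem about the second Postnikov stage of $N$. In Section \ref{s:constr} we solve this problem, which completes the proofs of Theorems \ref{main} and \ref{surfaces}.

Section \ref{s:applic} has applications to connected sums, to the simplicial volume and to algebraic surfaces. There we also show that condition \ref{c1} ceases to be sufficient in every dimension $n\ge5$.

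\section{Restrictions imposed by a circle factor}\label{s:circle}

We begin with standard consequences of Poincar\'e duality.

\begin{lem}\label{basic}
Let $f\colon X\to N$ be a map of non-zero degree between $n$-manifolds, and let $\Gamma=\pi_1(N)$.
\begin{enumerate}[noitemsep,label=(\arabic*)]
\item\label{b1} There is a grading-preserving map of $H^*(N)$-modules $f_!\colon H^*(X)\to H^*(N)$ with $f_!f^*=\mathrm{id}$.
\item\label{b2} For every $\Q\Gamma$-module $V$, the map $H_*(X;V)\to H_*(N;V)$ is surjective. Moreover $H_2(X;V)\to H_2(\Gamma;V)$ is surjective, and $H^2(\Gamma;V)\to H^2(X;V)$ is injective.
\item\label{b3} The image of $H_{n-1}(X)$ in $H_{n-1}(\Gamma)$ is $H^1(\Gamma)\cap\mu_N$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugating $f_*$ by Poincar\'e duality and dividing by the degree gives a left inverse of $f^*$, for any coefficients $V$. This proves \ref{b1}. It also proves \ref{b2}, since $c$ is $2$-connected. For \ref{b3}, note that $H_{n-1}(N)=H^1(N)\cap[N]$.
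\end{proof}

Finite covers of $N$ will be used freely. They do not affect rational essentiality, by the transfer. If $X_1\times X_2$ dominates $N$, then every finite cover of $N$ is dominated by a product of finite covers of $X_1$ and $X_2$. Finally, a dominant map becomes surjective on fundamental groups after it is lifted to a suitable finite cover of $N$.

\begin{thm}\label{circle}
Let $N$ be a rationally essential manifold, of any dimension, that is dominated by $S^1\times Y$. Then $\pi_1(N)$ is virtually of the form $\Z\times G$, and $\chi(N)=0$.
\end{thm}

\begin{proof}
We may assume that $f\colon S^1\times Y\to N$, of degree $d\neq0$, is surjective on fundamental groups. The image $z\in\Gamma$ of the circle is then central. The homomorphism $\Z\times\Gamma\to\Gamma$, $(j,\gamma)\mapsto z^j\gamma$, defines an operator $D\colon H_*(\Gamma)\to H_{*+1}(\Gamma)$, the product with $[S^1]$. It satisfies $D^2=0$, because $H_2(\Z)=0$. With $h=c\circ f$, we have $h_*([S^1]\times y)=D(h_*y)$ for $y\in H_*(Y)$.

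Suppose that $z$ vanishes in $H_1(\Gamma)$. Write $f_*[Y]=v\cap[N]$ with $v\in H^1(N)$. Since $v(z)=0$, the class $f^*v$ is pulled back from some $v'\in H^1(Y)$, and
\[
d\,f_*[Y]=f_*\big(f^*v\cap[S^1\times Y]\big)=\pm f_*\big([S^1]\times(v'\cap[Y])\big).
\]
So $h_*[Y]$ lies in the image of $D$, and $d\,\mu_N=D(h_*[Y])=0$. This is a contradiction.

Hence there is $\varphi\colon\Gamma\to\Z$ with $\varphi(z)\ne0$, and $\langle z\rangle\times\ker\varphi$ has finite index in $\Gamma$. Let $\gamma\in\Gamma$ act on the field $\Q(t)$ by $t^{\varphi(\gamma)}$. Then $H_*(S^1\times Y;\Q(t))=0$ by the K\"unneth formula. By Lemma \ref{basic}\ref{b2} we get $H_*(N;\Q(t))=0$, so that $\chi(N)=0$.
\end{proof}

\section{Restrictions imposed by a product of surfaces}\label{s:surf}

\subsection{The fundamental group}
We use two results from group theory. By Dunwoody \cite{Dun--79}, a finitely generated group of cohomological dimension at most one over $\Q$ is virtually free. By Bowditch \cite{Bow--04}, a finitely presented group $G$ with $\dim_\Q H^2(G;\Q G)=1$ is virtually a surface group.

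\begin{thm}\label{normal}
Let $N$ be a four-manifold dominated by a product of two surfaces. After passing to finite covers of $N$ and of the surfaces, there is a dominant map $f\colon\Sigma_1\times\Sigma_2\to N$ such that
\[
\Gamma=C\times G_1\times G_2,\qquad f_*\pi_1(\Sigma_i)=C\times G_i .
\]
Here $C$ is free abelian of finite rank, and each $G_i$ is a finitely generated free group or a surface group. If $G_i$ is a surface group, then $\Sigma_i\to BG_i$ has non-zero degree. If $G_i$ is non-abelian, then $b_1(G_i)\ge5$.
\end{thm}

From now on the subscripts $1$ and $2$ on $\Sigma$ label the factors, and do not indicate the genus. The proof rests on the following lemma, in which $V^G$ and $V_G$ denote invariants and coinvariants.

\begin{lem}\label{dichotomy}
Let $G$ be a finitely presented group, and $\Sigma\to BG$ a map from a surface that is surjective on fundamental groups. Assume that
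\[
H^2(G;V)\longrightarrow H^2(\Sigma;V)=V_G
\]
is injective for every $\Q G$-module $V$ with $V^G=0$. Then either $G$ is virtually free, or $G$ is virtually a surface group and $[\Sigma]$ has non-zero image in $H_2(G)$.
\end{lem}

\begin{proof}
We may assume that $G$ has one end or infinitely many, as otherwise it is virtually free. The displayed map is the cap product with the image of $[\Sigma]$. Taking $V=\Q G$, we see that $H^2(G;\Q G)$ has dimension at most one. If the dimension is one, Bowditch's theorem gives the second alternative. So assume $H^2(G;\Q G)=0$.

We first recall why $H^1(G;\Q G)$ has no non-zero $G$-invariant element. This module consists of the locally constant functions on the space of ends, modulo constants. Such a function $\phi$ has finitely many values, so it is invariant if its class is. Suppose that $\phi$ is invariant and not constant. Choose a finite connected subgraph $F$ of a Cayley graph whose complement has at least three unbounded components, with $\phi$ constant on the ends of each. Pick two components with different values, and translate $F$ into a third. The first two then lie in a single component of the complement of the translate, contradicting invariance.

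Let $g_1,\dots,g_s$ generate $G$, and consider the associated exact sequence
\[
0\longrightarrow\Omega\longrightarrow(\Q G)^s\longrightarrow\Q G\longrightarrow\Q\longrightarrow0 .
\]
Its class $x\in H^2(G;\Omega)$ vanishes only if the augmentation ideal is projective. By Dunwoody's theorem it suffices to prove $x=0$.

Let $w\in\Omega$ represent the image of $x$ in $\Omega_G$. Define $V$ by the sequence
\[
0\longrightarrow\Q G\overset{j}{\longrightarrow}\Omega\oplus(\Q G)^s\longrightarrow V\longrightarrow0,
\qquad j(1)=(w,\,1-g_1,\dots,1-g_s).
\]
The map $j$ is injective because $G$ is infinite. The middle term has no invariants, so $V^G$ is the kernel of the map induced by $j$ on $H^1(G;\Q G)$. Classes in this kernel are fixed by every $g_i$. Hence $V^G=0$.

By construction, $w$ vanishes in $V_G$. The hypothesis therefore shows that $x$ maps to zero in $H^2(G;V)$. But $H^2(G;\Omega)\to H^2(G;V)$ is injective, because $H^2(G;\Q G)=0$. Thus $x=0$.
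\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
We may assume that $f$ is surjective on fundamental groups. The subgroups $\Gamma_i=f_*\pi_1(\Sigma_i)$ commute and generate $\Gamma$, so they are normal and $C_0=\Gamma_1\cap\Gamma_2$ is central. Put
\[
Q_1=\Gamma/\Gamma_2=\Gamma_1/C_0,\qquad Q_2=\Gamma/\Gamma_1=\Gamma_2/C_0 .
\]
These groups are finitely presented, since the $\Gamma_i$ are finitely generated. As $\Gamma/C_0=Q_1\times Q_2$, the central subgroup $C_0$ is finitely generated.

Let $V$ be a $\Q Q_1$-module without invariants. Conjugation by $\Gamma$ acts trivially on the abelianization of $\Gamma_2$, so $H^1(\Gamma_2;V)^{Q_1}=\Hom(\Gamma_2,V^{Q_1})=0$. By the five-term sequence, $H^2(Q_1;V)\to H^2(\Gamma;V)$ is injective. By Lemma \ref{basic}\ref{b2}, so is $H^2(Q_1;V)\to H^2(\Sigma_1\times\Sigma_2;V)$. This map factors through $H^2(\Sigma_1;V)$. Hence Lemma \ref{dichotomy} applies to $Q_1$, and likewise to $Q_2$.

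Choose a free or surface subgroup $G_i$ of finite index in $Q_i$. We claim that, after shrinking $G_i$, the central extension $\Gamma_i\to Q_i$ splits over $G_i$. This is clear in the free case. In the surface case, a finite cover of $\Sigma_i$ maps to $BG_i$ with some degree $d\ne0$, and the extension splits when pulled back to this cover. So its class in $H^2(G_i;C_0)=C_0$ is killed by $d$, and it splits over any subgroup of index $|d|$.

Shrinking further, we arrange that $b_1(G_i)\ge5$ if $G_i$ is non-abelian. Let $C$ be a free abelian subgroup of finite index in $C_0$. It remains to pass to the covers of $N$ and $\Sigma_i$ corresponding to $C\times G_1\times G_2$ and $C\times G_i$.
\end{proof}

We keep the notation of Theorem \ref{normal} for the rest of this section. Put
\[
W=H_1(\Gamma),\qquad W_i=H_1(C\times G_i),
\]
so that $W=W_1+W_2$ and $W_1\cap W_2=C\otimes\Q$. The algebra $H^*(\Gamma)$ is generated in degree one, so abelianization embeds $H_*(\Gamma)$ in $\Lambda^*W$. Let $\alpha\in\Lambda^2W_1$ and $\beta\in\Lambda^2W_2$ be the images of $[\Sigma_1]$ and $[\Sigma_2]$. Then $\alpha\wedge\beta=\deg(f)\,\mu_N$. Writing $i_\xi$ for contraction, Lemma \ref{basic}\ref{b3} gives
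\begin{equation}\label{key}\tag{$*$}
W_1\wedge\beta+W_2\wedge\alpha=\{\,i_\xi(\alpha\wedge\beta)\mid\xi\in W^*\}.
\end{equation}

\subsection{Essential manifolds}

\begin{prop}\label{essential}
A rationally essential four-manifold dominated by a product of two surfaces satisfies \ref{c3} or \ref{c4}.
\end{prop}

This is a matter of linear algebra. The \textbf{support} of an element of $\Lambda^jW$ is the smallest subspace $U$ such that the element lies in $\Lambda^jU$.

\begin{lem}\label{linear}
Let $W=W_1+W_2$ be a finite-dimensional rational vector space. Let $\alpha\in\Lambda^2W_1$ and $\beta\in\Lambda^2W_2$ satisfy \eqref{key} and $\alpha\wedge\beta\ne0$. Then one of the following holds:
\begin{enumerate}[noitemsep,label=(\alph*)]
\item\label{la} $W_1\cap W_2=0$;
\item\label{lb} $\dim W=4$;
\item\label{lc} $\dim W_1=2$ or $\dim W_2=2$;
\item\label{ld} $W_1=W_2=W$, and $\alpha$, $\beta$ are proportional and non-degenerate.
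\end{enumerate}
\end{lem}

\begin{proof}
Put $\mu=\alpha\wedge\beta$. We first show that the support of $\mu$ is $W$. Otherwise $i_\xi\mu=0$ for some $\xi\ne0$, say with $\xi|_{W_1}\ne0$. Contractions anticommute, so $i_\xi$ kills the right-hand side of \eqref{key}. Thus $\xi(x)\beta=x\wedge i_\xi\beta$ for all $x\in W_1$. It follows that $x\wedge\beta=0$ whenever $\xi(x)\neq0$. Such vectors span $W_1$, so $\mu=0$, a contradiction.

In particular, the supports of $\alpha$ and $\beta$ together span $W$. If $\alpha$ and $\beta$ are proportional, we get \ref{ld}. Assume from now on that they are not, that $\dim W\ge5$, and that $W_1\cap W_2\ne0$. We shall prove \ref{lc}. Consider
\[
\Phi\colon W_1\oplus W_2\longrightarrow\Lambda^3W,\qquad \Phi(x,y)=x\wedge\beta+y\wedge\alpha .
\]
By \eqref{key} its rank is at most $\dim W$. Hence
\begin{equation}\label{kernel}\tag{$**$}
\dim\ker\Phi\ \ge\ \dim(W_1\cap W_2)\ >\ 0 .
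\end{equation}

Suppose that $\Phi(x,y)=0$ with $x,y$ linearly independent. Then $x\wedge y\wedge\alpha=x\wedge y\wedge\beta=0$, so
\[
\alpha=x\wedge a+y\wedge a',\qquad\beta=x\wedge b+y\wedge b'
\]
for suitable vectors. The equation $\Phi(x,y)=0$ becomes $x\wedge y\wedge(b'-a)=0$. Therefore $\mu=y\wedge a'\wedge x\wedge b$, whose support has dimension four. This is impossible.

So every non-zero element of $\ker\Phi$ has the form $(sw,tw)$ with $s,t\in\Q$. The bivector $\gamma=s\beta+t\alpha$ is non-zero and satisfies $w\wedge\gamma=0$. Hence it is decomposable, and its support is a plane $U$ containing $w$. The ratio $s:t$ is unique, because two independent decomposable combinations of $\alpha$ and $\beta$ would force $\dim W\le4$. Thus
\[
\ker\Phi=\{(sw,tw)\mid w\in U,\ sw\in W_1,\ tw\in W_2\}.
\]

If $st\ne0$, then \eqref{kernel} gives $W_1\cap W_2\subset U$. Both $\alpha$ and $\beta$ are supported in $W_i+U$, so $W=W_i+U$ for $i=1,2$. As $W_i$ meets $U$ non-trivially, it has codimension at most one. Then $\dim(W_1\cap W_2)\ge3$, a contradiction.

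By symmetry we may therefore assume $t=0$. Now $U\subset W_2$ is the support of $\beta$, and $W=W_1+U$. Moreover \eqref{kernel} gives $W_1\cap W_2=W_1\cap U$. Hence $W_2=U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{essential}]
In case \ref{la} we have $\Gamma=G_1\times G_2$. Both factors are surface groups, since $H_4(\Gamma)\ne0$. In case \ref{lb} the $G_i$ are abelian, so $\Gamma=\Z^2\times\Z^2$. In case \ref{lc}, say with $\dim W_2=2$, we have $C\times G_2=\Z^2$ and $\Gamma=\Z^2\times G_1$. Again $H_4(\Gamma)\ne0$ shows that $G_1$ is a surface group. In case \ref{ld} the $G_i$ are trivial, and either $\Gamma=\Z^4$ or $N$ is of symmetric square type.
\end{proof}

\subsection{Inessential manifolds}

\begin{prop}\label{inessential}
A rationally inessential four-manifold dominated by a product of two surfaces satisfies \ref{c5}.
\end{prop}

\begin{proof}
Here \eqref{key} says that $W_1\wedge\beta=W_2\wedge\alpha=0$. If $G_1$ is a non-abelian surface group, then $\alpha$ has rank at least four. So $W_2=0$ and $\Gamma=G_1$. The same applies to $G_2$. If both $G_i$ are abelian, so is $\Gamma$. We may therefore assume that $G_1$ is non-abelian free, and that $G_2$ is non-abelian free or abelian.

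We identify $H^1(N)$ with $H^1(\Gamma)$, and regard $H^2(\Gamma)$ as a subspace of $H^2(N)$. Put $L=H^1(G_1)\subset H^1(\Gamma)$, so that $f^*L\subset H^1(\Sigma_1)$. We claim that
\[
f_!\,H^1(\Sigma_1)\subset L .
\]
Indeed, for $\phi\in H^1(\Sigma_1)$ there is a non-zero $\xi\in L$ with $f^*\xi\cup\phi=0$, since this is a single linear condition. Then $\xi\cup f_!\phi=0$ in $H^2(\Gamma)$, and the K\"unneth formula shows that $f_!\phi\in L$.

If $G_2$ is non-abelian free, the claim applies to both factors. As $f_!$ is surjective, $C$ is trivial and $\Gamma=G_1\times G_2$.

If $G_2$ is abelian, then $\Gamma=G_1\times\Z^r$ with $\Z^r=C\times G_2$, and we must show that $r\le1$. Otherwise choose independent classes $u,v\in H^1(\Z^r)\subset H^1(\Gamma)$. Write $f^*u=u_1+u_2$ and $f^*v=v_1+v_2$, with $u_i,v_i\in H^1(\Sigma_i)$. From $H_1(G_1)\wedge\beta=0$ we get $\beta=0$, hence $u_2\cup v_2=0$. In other words,
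\[
(f^*u-u_1)\cup(f^*v-v_1)=0 .
\]
By duality on $\Sigma_1$, we can write $u_1\cup v_1=f^*\xi\cup\phi$ with $\xi\in L$ and $\phi\in H^1(\Sigma_1)$. Applying $f_!$, we obtain
\[
u\cup v=u\cup f_!v_1+f_!u_1\cup v-\xi\cup f_!\phi\ \in\ L\cup H^1(\Gamma).
\]
This is false, as one sees by restricting to $\Z^r$.
\end{proof}

\section{Fundamental classes in the second Postnikov stage}\label{s:post}

Let $N$ be a four-manifold, $\Gamma=\pi_1(N)$, $A=\pi_2(N)$ and $A_\Q=A\otimes\Q$. Factor the classifying map as
\[
N\overset{\iota}{\longrightarrow}P\overset{p}{\longrightarrow}B\Gamma ,
\]
where $\iota$ is $3$-connected and $p$ is a fibration with fibre $K=K(A,2)$. A map to $B\Gamma$ lifts to $P$ if and only if it pulls the $k$-invariant $\kappa\in H^3(\Gamma;A)$ back to zero. Put $\nu=\iota_*[N]\in H_4(P)$.

The idea of studying maps to $N$ by means of this class comes from the homotopy classification of four-manifolds, by Hambleton and Kreck \cite{HamK--88} and by Baues and Bleile \cite{BaB--08}. We need the following version.

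\begin{lem}\label{lift}
Assume $\nu\neq0$. Let $g\colon X_1\times X_2\to P$ be a map from a four-dimensional product, surjective on fundamental groups, such that $g_*[X_1\times X_2]$ is a non-zero rational multiple of $\nu$. If $\dim X_2\ge2$, then $N$ is dominated by $X_1\times X_2'$ for some $X_2'$.
\end{lem}

\begin{proof}
Put $X=X_1\times X_2$. The homotopy fibre of $\iota$ is $2$-connected, so the only obstruction to lifting $g$ is $g^*o$, for a class $o\in H^4(P;\pi_3(N))$ with $\iota^*o=0$. Under Poincar\'e duality, $g^*o$ corresponds to
\[
o\cap g_*[X]\in H_0(X;\pi_3(N))=\pi_3(N)_\Gamma .
\]
The equality uses surjectivity on fundamental groups. Some multiple $m\,g_*[X]$ with $m\ge1$ is an integral multiple of $\iota_*[N]$ in $H_4(P;\Z)$. So the obstruction is killed by $m$.

Let $X_2'$ be the connected sum of $m$ copies of $X_2$. It maps to $X_2$ with degree $m$, surjectively on fundamental groups. The composition $X_1\times X_2'\to P$ therefore lifts to $N$. The lift has non-zero degree, since $m\,g_*[X]\ne0$ rationally.
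\end{proof}

The case $\nu=0$ is treated directly. The last step below is a variant of the branched coverings in \cite{KoN--13,Neo--14}.

\begin{lem}\label{degenerate}
If $\nu=0$, then $N$ is dominated by the product of a surface and $S^2$, and hence also by the product of a surface and $S^1\times S^1$.
\end{lem}

\begin{proof}
For every $\Q\Gamma$-module $V$, the classes in $H^2(N;V)$ and $H^2(N;V^*)$ come from $P$. So the duality pairing between these groups vanishes, and $H^2(N;V)=0$. It follows that $A_\Q=0$, and that $\Gamma$ has cohomological dimension at most one over $\Q$. Passing to a finite cover, we may assume that $\Gamma$ is free on $t_1,\dots,t_k$.

We show that $N$ is dominated by $N_k=\#_k(S^1\times S^3)$. For $k=0$, where $N_0=S^4$, this is the rational Hurewicz theorem. For $k\ge1$, that theorem and the spectral sequence of the universal cover give
\[
H_4(N)\cong H_1(\Gamma;\pi_3(N)\otimes\Q)
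=\Big\{(a_i)\in(\pi_3(N)\otimes\Q)^k\ \Big|\ \sum_i(t_i-1)a_i=0\Big\}.
\]
Choose $a_i\in\pi_3(N)$ that satisfy this equation integrally and are not all torsion. The manifold $N_k$ is obtained from a wedge of circles $t_i$ and three-spheres $s_i$ by attaching a four-cell along $\sum_i(t_i-1)s_i$. So $t_i\mapsto t_i$, $s_i\mapsto a_i$ extends to a map $N_k\to N$. Its degree is non-zero, by naturality of the displayed isomorphism.

Finally, let $D$ be a disc with $k$ holes, and $\lambda\ge0$ a smooth defining function for $\partial D$. Realize the surface of genus $k$ as $\{(x,t)\in D\times\R\mid t^2=\lambda(x)\}$, and $N_k$ as $\{(x,w)\in D\times\R^3\mid |w|^2=\lambda(x)\}$. For $u\in S^2$, send $((x,t),u)$ to $(x,tu)$. This map has degree $\pm2$, since the involution $(t,u)\mapsto(-t,-u)$ preserves the orientation.
\end{proof}

It remains to describe $H_4(P)$. The rational homology of $K$ is the symmetric algebra on $A_\Q$, placed in degree two. Let
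\[
\cS\subset\cK\subset H_4(P)
\]
be the image of $H_4(K)$ and the kernel of $p_*$. Then $\cS$ is spanned by the Pontryagin products $ab$ with $a,b\in A$, and the Serre spectral sequence of $p$ provides a surjection
\[
\theta\colon H_2(\Gamma;A_\Q)\longrightarrow\cK/\cS .
\]
The fibration $p$ is principal under the bundle of groups $E\to B\Gamma$ with fibre $K$ defined by the action of $\Gamma$ on $A$. Thus a map $g\colon X\to P$ and a class $u\in H^2(X;A)$ determine a map $g+u\colon X\to P$, with the same projection to $B\Gamma$ as $g$.

\begin{lem}\label{formula}
For a four-manifold $X$, and with a suitable sign convention for $\theta$,
\[
(g+u)_*[X]-g_*[X]\equiv\theta\big((pg)_*(u\cap[X])\big)\pmod{\cS}.
\]
\end{lem}

\begin{proof}
The left-hand side lies in $\cK$. We evaluate on an arbitrary $\eta\in H^4(P)$ that vanishes on $\cS$. Such a class has filtration at least two. Its leading term $a\in H^2(\Gamma;A_\Q^*)$ satisfies $\langle\eta,\theta(x)\rangle=\langle a,x\rangle$ for all $x$.

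Let $T=E\times_{B\Gamma}P$, and let $m,q\colon T\to P$ be the action and the projection. They agree on the zero section $P\subset T$, which is a retract. So $m^*\eta-q^*\eta$ lies in $H^4(T,P)$. The cohomology of the fibre pair $(K\times K,\{0\}\times K)$ vanishes in degrees zero and one, and is $A_\Q^*$ in degree two. Hence a class in $H^4(T,P)$ of filtration at least two is determined by its leading term in $H^2(\Gamma;A_\Q^*)$.

Classes in $H^2(K)$ are primitive, so the leading term of $m^*\eta-q^*\eta$ is $a$. This is also the leading term of $a\cup e$, where $e\in H^2(T,P;A)$ is pulled back from the tautological class of $E$. Therefore $m^*\eta-q^*\eta=a\cup e$. Pulling back along $(u,g)\colon X\to T$ gives the formula.
\end{proof}

\section{Construction of dominant maps}\label{s:constr}

We keep the notation of Section \ref{s:post}. By Lemma \ref{degenerate}, we may always assume that $\nu\ne0$.

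\subsection{Products with a circle factor}

For a central element $z\in\Gamma$, let $L_z$ be the component of the free loop space of $P$ that corresponds to $z$. Let $\cL_z\subset H_4(P)$ be the image of the linear map
\[
H_3(L_z)\longrightarrow H_4(P),\qquad y\longmapsto\mathrm{ev}_*([S^1]\times y).
\]

\begin{lem}\label{loops}
If $\nu\in\cL_z$, then $N$ is dominated by a product $S^1\times Y$. If $z$ acts trivially on $A$, then $\cS\subset\cL_z$.
\end{lem}

\begin{proof}
A multiple of any class in $H_3(L_z)$ is represented by a map from a three-manifold $Y$. The group $\pi_1(L_z)$ surjects onto the centralizer of $z$, which is $\Gamma$. After adding summands $S^1\times S^2$ to $Y$, we may thus assume that $S^1\times Y\to P$ is surjective on fundamental groups. Now Lemma \ref{lift} applies.

If $z$ acts trivially on $A$, the pullback of $p$ to a loop representing $z$ is the product $S^1\times K$. Let $t,x_1,x_2,x_3$ be the standard basis of $H^1(S^1\times T^3;\Z)$. Map $S^1\times T^3$ to $S^1\times K$ by the projection and by the class $a\,tx_1+b\,x_2x_3$, where $a,b\in A$. The image of the fundamental class is $\pm ab$.
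\end{proof}

\begin{thm}\label{construct1}
Every rationally inessential four-manifold is dominated by a product $S^1\times Y$.
\end{thm}

\begin{proof}
As $\nu\in\cK$, it suffices to show that $\cK\subset\cL_1$. We know that $\cS\subset\cL_1$.

Let $B_2$ be the $2$-skeleton of $B\Gamma$. Let $r\colon E_1\to B_2$ be the bundle of groups with fibre $K(A,1)$ defined by the action of $\Gamma$, and $e_1\in H^1(E_1;A)$ its tautological class. In the rational homology spectral sequence of $r$, fibrewise multiplication by $2$ acts on the row of height $j$ by $2^j$. So all differentials vanish, and the edge map
\[
H_3(E_1)\longrightarrow H_2(B_2;A_\Q),\qquad y\longmapsto \pm r_*(e_1\cap y),
\]
is surjective. It follows that $H_2(\Gamma;A_\Q)$ is spanned by the images of classes $v\cap[Y]$, where $Y$ is a three-manifold with a map to $B_2$ and $v\in H^1(Y;A)$.

For such a pair, choose a section of $p$ over $B_2$, and let $g$ be the composition $S^1\times Y\to Y\to B_2\to P$. Then $g_*[S^1\times Y]=0$. Let $u=t\times v$, where $t$ generates $H^1(S^1;\Z)$. The map $g+u$ sends the circle to a null-homotopic loop, so $(g+u)_*[S^1\times Y]\in\cL_1$. By Lemma \ref{formula}, this class is $\pm\theta(v\cap[Y])$ modulo $\cS$. Since $\theta$ is surjective, $\cK\subset\cL_1$.
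\end{proof}

\begin{thm}\label{construct2}
If $\Gamma$ is virtually $\Z\times G$ and $\chi(N)=0$, then $N$ is dominated by a product $S^1\times Y$.
\end{thm}

We may assume that $\Gamma=\langle z\rangle\times G$ with $\langle z\rangle$ infinite cyclic and, by Theorem \ref{construct1}, that $N$ is rationally essential. Then $G$ is finitely presented and not virtually free. Let $\widetilde N$ be the universal cover of $N$, and $\overline N$ the infinite cyclic cover with fundamental group $G$. The arguments for the next lemma are adapted from the study of four-dimensional mapping tori in \cite[Chapters 3 and 4]{Hil--02} and \cite{HiK--07}.

\begin{lem}\label{torus}
In this situation $z$ acts trivially on $A$, and
\[
H_1(G;A_\Q)=H_2(G;A_\Q)=0,\qquad H^2(G;A_\Q)=0,\qquad H_4(G)=0 .
\]
\end{lem}

\begin{proof}
The group $\Gamma$ has one end. So the only non-zero integral homology groups of $\widetilde N$ are $\Z$ in degree zero and $A$ in degree two. Let $\Lambda=\Z[z^{\pm1}]$, and let $R=\Q(z)[G]$ be the localization of $\Z\Gamma$ at the non-zero elements of $\Lambda$. Then $H_*(N;R)$ is concentrated in degree two. By duality, so is $H^*(N;R)$.

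Since $N$ has the homotopy type of a finite complex, it follows that $H_2(N;R)=A\otimes_\Lambda\Q(z)$ is stably free, of rank $\chi(N)=0$. By Kaplansky's theorem \cite{Mon--69}, one-sided inverses of square matrices over a group algebra in characteristic zero are two-sided. So this module is zero, and $A$ is a torsion $\Lambda$-module. Thus $\Hom_\Gamma(A,\Z\Gamma)=0$. Duality and the exact sequence
\[
0\longrightarrow H^2(\Gamma;\Z\Gamma)\longrightarrow H^2(N;\Z\Gamma)\longrightarrow\Hom_\Gamma(A,\Z\Gamma)
\]
now give $A\cong H^2(\Gamma;\Z\Gamma)\cong H^1(G;\Z G)$, with $z$ acting trivially.

By Dunwoody's accessibility theorem \cite{Dun--85}, $G$ is the fundamental group of a finite graph of groups with finite edge groups $G_e$ and vertex groups $G_v$ having at most one end. Some $G_v$ is infinite. The Mayer--Vietoris sequence reads
\[
0\longrightarrow\bigoplus_v(\Q G)^{G_v}\longrightarrow\bigoplus_e(\Q G)^{G_e}\longrightarrow A_\Q\longrightarrow0 .
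\]
The module $(\Q G)^H$ is zero for infinite $H$. For finite $H$ it is projective, and the augmentation identifies its coinvariants with $\Q$. Hence $H_2(G;A_\Q)=0$. Also $H_1(G;A_\Q)$ is the space of functions on the vertices that have zero coboundary and vanish where $G_v$ is infinite. This space is zero.

Next consider the exact sequence of $\Gamma$-modules of Laurent series
\[
0\longrightarrow A_\Q[z^{\pm1}]\longrightarrow A_\Q(\!(z)\!)\oplus A_\Q(\!(z^{-1})\!)\longrightarrow A_\Q[[z^{\pm1}]]\longrightarrow0 .
\]
The element $z-1$ annihilates $H_*(\widetilde N;\Z)$, so the chain complex of $\widetilde N$ becomes contractible when $z-1$ is inverted. As $z-1$ is invertible on the middle module, the homology of $N$ with these coefficients vanishes. By Shapiro's lemma and duality,
\[
H^2(\overline N;A_\Q)\cong H_2(N;A_\Q[[z^{\pm1}]])\cong H_1(N;A_\Q[z^{\pm1}])\cong H_1(G;A_\Q)=0 .
\]
Since $H^2(G;A_\Q)$ injects into $H^2(\overline N;A_\Q)$, it vanishes too.

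Finally, the spectral sequence of $\widetilde N\to\overline N$ gives an exact sequence $H_4(\overline N)\to H_4(G)\to H_1(G;A_\Q)$. Both outer terms are zero, the first because $\overline N$ is not compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construct2}]
Write $B\Gamma=S^1\times BG$, and let $t$ generate $H^1(S^1;\Z)$. By the Wang sequence, $t\cap[N]$ is the image of a class in $H_3(\overline N;\Z)$. Represent this class by a map from a three-manifold $Y$, and let $y$ be the composition $Y\to\overline N\to BG$. Since $H_4(G)=0$, we have $\mu_N=\pm[S^1]\times y_*[Y]$.

As $z$ acts trivially on $A$, we can write $\kappa=\kappa_3+t\times\kappa_2$ with $\kappa_j\in H^j(G;A)$. The class $\kappa_3$ is the $k$-invariant of $\overline N$, so $y^*\kappa_3=0$. By Lemma \ref{torus}, the class $y^*\kappa_2$ is killed by some integer $m\ge1$. Hence the product of $y$ with a self-map of $S^1$ of degree $m$ lifts to a map $g\colon S^1\times Y\to P$. For a suitable sign, $g_*[S^1\times Y]\pm m\nu\in\cK$.

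By Lemma \ref{torus} and the K\"unneth formula, $H_2(\Gamma;A_\Q)=0$. Thus $\cK=\cS\subset\cL_{z^m}$. Since $g_*[S^1\times Y]\in\cL_{z^m}$, we conclude that $\nu\in\cL_{z^m}$, and Lemma \ref{loops} applies.
\end{proof}

\subsection{Products of surfaces}

The classes represented by products of surfaces do not form a linear subspace, so we need a way to clear denominators. For a surface $\Sigma$ of positive genus, let $\Sigma^{(m)}$ be the connected sum of $m$ copies of $\Sigma$. Pinching and folding gives a map $\Sigma^{(m)}\to\Sigma$ of degree $m$. For $X=\Sigma_1\times\Sigma_2$, we obtain a map
\[
\rho\colon X^{(m)}=\Sigma_1^{(m)}\times\Sigma_2^{(m)}\longrightarrow X
\]
of degree $m^2$, which is surjective on fundamental groups.

\begin{lem}\label{denominators}
Let $V$ be a $\Z[\pi_1(X)]$-module.
\begin{enumerate}[noitemsep,label=(\arabic*)]
\item\label{d1} The image of $\rho_*$ in $H_2(X;V)$ contains $m\,H_2(X;V)$.
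\item\label{d2} Every class in $H^3(X;V)$ that is killed by $m$ is killed by $\rho^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_2\to C_1\to C_0$ be the chain complex over $\Z[\pi_1(\Sigma)]$ of the standard cell structure on $\Sigma$. The two-cell of $\Sigma^{(m)}$ is attached along a product of $m$ copies of the surface relator. Over the same ring, its chain complex is therefore $C_2\to C_1^{\oplus m}\to C_0$, with boundary maps $(\partial,\dots,\partial)$ and $\sum\partial$. The map to $\Sigma$ is multiplication by $m$ in degree two, the sum in degree one, and the identity in degree zero.

Let $D$ and $D'$ be the tensor product complexes of $X$ and $X^{(m)}$. Then $D'_1=D_1^{\oplus m}$ and $D'_3=D_3^{\oplus m}$. The summands of $D'_2$ of bidegrees $(2,0)$ and $(0,2)$ agree with those of $D_2$. Its part of bidegree $(1,1)$ consists of copies of that of $D_2$, indexed by pairs $(i,j)$ with $1\le i,j\le m$.

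Define $\sigma\colon D_1\to D_1'$ to be the diagonal, and $\tau\colon D'_3\to D_3$ to be the sum. In degree two, let $\sigma\colon D_2\to D'_2$ and $\tau\colon D'_2\to D_2$ be the identity in bidegrees $(2,0)$ and $(0,2)$. In bidegree $(1,1)$, let $\sigma$ be the diagonal map into the copies with $i=j$, and let $\tau$ be the sum over these copies. Checking each summand gives
\[
\partial\sigma=\sigma\partial,\quad\rho\sigma=m\quad\text{on }D_2,\qquad\qquad
\partial\tau=\tau\partial,\quad\rho=m\tau\quad\text{on }D'_3 .
\]
The first pair of identities proves \ref{d1}. If a $3$-cocycle $x$ satisfies $mx=\lambda\partial$, the second pair gives $x\rho=\lambda\partial\tau=\lambda\tau\partial$. This proves \ref{d2}.
\end{proof}

\begin{prop}\label{criterion}
Let $X$ be a product of two surfaces of positive genus, and $h\colon X\to B\Gamma$ a map that is surjective on fundamental groups. Assume that
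\begin{enumerate}[noitemsep,label=(\roman*)]
\item\label{i} $h_*[X]=q\,\mu_N$ for some $q\in\Q\smallsetminus\{0\}$;
\item\label{ii} $h^*\kappa$ vanishes in $H^3(X;A_\Q)$;
\item\label{iii} $h_*\colon H_2(X;A_\Q)\to H_2(\Gamma;A_\Q)$ is surjective.
\end{enumerate}
Then $N$ is dominated by a product of two surfaces.
\end{prop}

\begin{proof}
The hypotheses persist when $h$ is replaced by $h\rho$. By \ref{ii} the class $h^*\kappa$ is torsion. By Lemma \ref{denominators}\ref{d2}, we may thus assume that $h$ lifts to $g\colon X\to P$. Then $\delta=q\nu-g_*[X]$ lies in $\cK$. By \ref{iii}, there are $m\ge1$ and $x\in H_2(X;A)$ with $\theta(h_*x)\equiv m\delta$ modulo $\cS$.

Lemma \ref{denominators}\ref{d1} and duality provide $u\in H^2(X^{(m)};A)$ with $\rho_*(u\cap[X^{(m)}])=mx$. By Lemma \ref{formula},
\[
(g\rho+u)_*[X^{(m)}]\equiv m^2g_*[X]+m^2\delta=m^2q\,\nu\pmod{\cS}.
\]
Composing with another map $\rho$ and changing notation, we obtain $g\colon\Sigma_1\times\Sigma_2\to P$, still surjective on fundamental groups, whose class differs from a non-zero multiple of $\nu$ by a finite sum of products $ab$ with $a,b\in A$.

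These terms can be removed one at a time. Deform $g$ to be constant on a product $D_1\times D_2$ of discs. Replace each $D_i$ by a punctured torus $T_i$, and compose $g$ with the collapsing maps. The new map is constant on $T_1\times T_2$. Let $x_i,y_i$ be a basis of $H^1(T_i,\partial T_i;\Z)$. The relative class
\[
a\,(x_1\times x_2)+b\,(y_1\times y_2)
\]
defines a map $T_1\times T_2\to K$ that is constant on the boundary. Using it to redefine our map on $T_1\times T_2$ changes the image of the fundamental class by $\pm ab$, and the sign can be chosen by replacing $a$ with $-a$. After finitely many such steps, Lemma \ref{lift} applies.
\end{proof}

\begin{thm}\label{construct3}
A four-manifold satisfying \ref{c3}, \ref{c4} or \ref{c5} is dominated by a product of two surfaces.
\end{thm}

\begin{proof}
Assume \ref{c3} or \ref{c4}. After passing to a finite cover of $N$, there is a four-manifold $N'$ with the same fundamental group and with $\mu_{N'}$ a non-zero multiple of $\mu_N$. In case \ref{c3} we take for $N'$ a product of surfaces. In case \ref{c4} we take the symmetric square of Example \ref{symsq}, having passed to a sublattice spanned by a multiple of a rational symplectic basis for $\omega$. In both cases there is a dominant map $X\to N'$ from a product of surfaces that is surjective on fundamental groups. Let $h$ be its composition with $N'\to B\Gamma$.

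Condition \ref{i} is clear, and \ref{iii} follows from Lemma \ref{basic}\ref{b2}. Since $\kappa$ vanishes on $N$, we have $\kappa\cap\mu_N=0$, and so $\kappa\cap\mu_{N'}=0$ in $H_1(\Gamma;A_\Q)=H_1(N';A_\Q)$. By duality $\kappa$ vanishes rationally on $N'$, which gives \ref{ii}.

Now assume \ref{c5}, and pass to a finite cover whose fundamental group is one of those listed. We choose $h$ to factor through a $2$-complex $Z$ that is a retract of $X$. Then \ref{i} and \ref{ii} hold, and \ref{iii} only has to be checked for $Z\to B\Gamma$.

If $\Gamma=\pi_1(\Sigma)$, take $X=\Sigma\times T^2$ and $Z=\Sigma$. A wedge $R_k$ of $k$ circles is a retract of a surface of positive genus. So for $\Gamma=F_k\times F_\ell$ we can take $Z=R_k\times R_\ell$. In both cases $Z=B\Gamma$.

For $\Gamma=\Z^r$, take $Z=R_r\times R_r$, mapped to the torus $T^r$ by addition. Let $e_i$ and $e'_i$ be the edges of the two factors. On chain complexes over $\Q\Gamma$, the map sends $e_i$ and $e'_i$ to $e_i$, and $e_i\times e'_j$ to $e_i\wedge e_j$. The formulas
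\[
e_i\longmapsto\tfrac12(e_i+e'_i),\qquad e_i\wedge e_j\longmapsto\tfrac12(e_i\times e'_j-e_j\times e'_i)
\]
define a chain map splitting it in degrees at most two. This gives \ref{iii}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{surfaces}]
Theorem \ref{surfaces} follows from Propositions \ref{essential} and \ref{inessential} and Theorem \ref{construct3}. The last assertion of Theorem \ref{main} follows from Theorems \ref{circle}, \ref{construct1} and \ref{construct2}. Together they give the first assertion, since \ref{c5} implies \ref{c1}.
\end{proof}

\section{Applications and higher dimensions}\label{s:applic}

\subsection{Connected sums and simplicial volume}

\begin{exe}
Let $N_0$ be a simply connected four-manifold.
\begin{enumerate}[noitemsep,label=(\arabic*)]
\item The connected sum of $N_0$ and a product of two surfaces is dominated by a product of two surfaces, by Theorem \ref{surfaces}.
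\item For a hyperbolic three-manifold $Y$, the sum $(S^1\times Y)\# N_0$ is dominated by a product if and only if $b_2(N_0)=0$. Indeed, of the conditions in Theorem \ref{main} only \ref{c2} can hold, and the Euler characteristic is $b_2(N_0)$. So the answer to Question \ref{question} is not determined by $\Gamma$ and $\mu_N$ alone.
\end{enumerate}
\end{exe}

\begin{cor}
A four-manifold of positive simplicial volume is dominated by a product if and only if its fundamental group is virtually a product of two non-abelian surface groups.
\end{cor}

\begin{proof}
The simplicial volume of $N$ is the $\ell^1$-semi-norm of $\mu_N$ \cite{Gro--82}, so $N$ is rationally essential. This semi-norm vanishes if $N$ is dominated by $S^1\times Y$, if $\Gamma$ is virtually abelian, or if $\Gamma$ is virtually the product of $\Z^2$ and a surface group. Now apply Theorem \ref{main}.
\end{proof}

\subsection{Algebraic surfaces}

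Domination by products of curves in the sense of algebraic geometry was studied by Schoen \cite{Sch--96}. The following may be compared with the structure theorem of \cite{BCGP--12}, which concerns quotients of products of curves by diagonal actions of finite groups.

\begin{cor}
Let $S$ be a smooth complex projective surface that admits a dominant rational map from a product of two curves. Then $\pi_1(S)$ is virtually a free abelian group, a surface group, or a product of two surface groups.
\end{cor}

\begin{proof}
A blow-up of a product of smooth projective curves maps to $S$ with non-zero degree. By Theorem \ref{surfaces}, this blow-up is dominated by a product of two surfaces, and hence so is $S$. It remains to exclude finite covers with fundamental group $F_k\times F_\ell$, $k\ge2$. On such a cover, hard Lefschetz gives a symplectic form on the first cohomology for which $H^1(F_k)$ and $H^1(F_\ell)$ are isotropic. So $k=\ell$. The same would apply to the subgroup $F_{2k-1}\times F_\ell$ of index two, which is absurd.
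\end{proof}

\subsection{Higher dimensions}

Every rationally inessential manifold of dimension two, three or four is dominated by a product, by \cite{KoN--13} and Theorem \ref{construct1}. This range is the best possible.

\begin{prop}
For every $n\ge5$ there is a rationally inessential $n$-manifold that is not dominated by a product.
\end{prop}

\begin{proof}
Put $a=3$ and $b=n-2$, and let $T^j_0$ be the $j$-torus with an open ball removed. Consider
\[
N=(T^a_0\times S^{b-1})\cup_{S^{a-1}\times S^{b-1}}(S^{a-1}\times T_0^b).
\]
Then $\Gamma=\Z^a*\Z^b$ and $B\Gamma=T^a\vee T^b$, so $N$ is rationally inessential. Let $g\colon N\to S^a\vee S^b$ be the classifying map followed by the collapse onto the top cells. The preimages of generic points of the two spheres are $\{x\}\times S^{b-1}$ and $S^{a-1}\times\{y\}$. Both are null-homologous, and their linking number is $\pm1$.

For any map $\phi\colon X\to S^a\vee S^b$ that vanishes on reduced rational cohomology, the functional cup product of the two generators \cite{Ste--49} is a class $H(\phi)\in H^n(X)$ with no indeterminacy. It is natural and homotopy invariant. The linking number above computes $H(g)$, so $H(g)\neq0$.

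Suppose that $f\colon X_1\times X_2\to N$ has non-zero degree. The group $\Gamma$ is torsion-free, and it is not presentable by a product \cite[Corollary 9.2]{KoL--13}. So one factor, say $X_2$, has trivial image in $\Gamma$. Then $gf$ factors up to homotopy through the projection to $X_1$, and the resulting map on $X_1$ also vanishes on reduced cohomology. Hence $f^*H(g)$ is pulled back from $H^n(X_1)=0$. This contradicts the injectivity of $f^*$.
\end{proof}

\begin{thebibliography}{BCGP--12}

\bibitem[BaB--08]{BaB--08} H.-J.~Baues and B.~Bleile, \emph{Poincar\'e duality complexes in dimension four}, Algebr. Geom. Topol. \textbf{8} (2008), 2355--2389.

\bibitem[BCGP--12]{BCGP--12} I.~Bauer, F.~Catanese, F.~Grunewald and R.~Pignatelli, \emph{Quotients of products of curves, new surfaces with $p_g=0$ and their fundamental groups}, Amer. J. Math. \textbf{134} (2012), 993--1049.

\bibitem[Bow--04]{Bow--04} B.~H.~Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004), 11--62.

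\bibitem[Dun--79]{Dun--79} M.~J.~Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. \textbf{38} (1979), 193--215.

\bibitem[Dun--85]{Dun--85} M.~J.~Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. \textbf{81} (1985), 449--457.

\bibitem[Gro--82]{Gro--82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem[Gro--99]{Gro--99} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[HaK--16]{HaK--16} P.~de la Harpe and D.~Kotschick, \emph{Presentability by products for some classes of groups}, arXiv preprint, 2014, revised 2016.

\bibitem[HamK--88]{HamK--88} I.~Hambleton and M.~Kreck, \emph{On the classification of topological $4$-manifolds with finite fundamental group}, Math. Ann. \textbf{280} (1988), 85--104.

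\bibitem[Har--16]{Har--16} P.~de la Harpe, \emph{Brouwer degree, domination of manifolds, and groups presentable by products}, arXiv:1609.06637.

\bibitem[HiK--07]{HiK--07} J.~A.~Hillman and D.~H.~Kochloukova, \emph{Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes}, Math. Z. \textbf{256} (2007), 45--56.

\bibitem[Hil--02]{Hil--02} J.~A.~Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr. \textbf{5}, 2002.

\bibitem[KoL--09]{KoL--09} D.~Kotschick and C.~L\"oh, \emph{Fundamental classes not representable by products}, J. London Math. Soc. \textbf{79} (2009), 545--561.

\bibitem[KoL--13]{KoL--13} D.~Kotschick and C.~L\"oh, \emph{Groups not presentable by products}, Groups Geom. Dyn. \textbf{7} (2013), 181--204.

\bibitem[KoN--13]{KoN--13} D.~Kotschick and C.~Neofytidis, \emph{On three-manifolds dominated by circle bundles}, Math. Z. \textbf{274} (2013), 21--32.

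\bibitem[Mac--62]{Mac--62} I.~G.~Macdonald, \emph{Symmetric products of an algebraic curve}, Topology \textbf{1} (1962), 319--343.

\bibitem[Mon--69]{Mon--69} M.~S.~Montgomery, \emph{Left and right inverses in group algebras}, Bull. Amer. Math. Soc. \textbf{75} (1969), 539--540.

\bibitem[Neo--14]{Neo--14} C.~Neofytidis, \emph{Branched coverings of simply connected manifolds}, Topology Appl. \textbf{178} (2014), 360--371.

\bibitem[Neo--18]{Neo--18} C.~Neofytidis, \emph{Fundamental groups of aspherical manifolds and maps of non-zero degree}, Groups Geom. Dyn. \textbf{12} (2018), 637--677.

\bibitem[Sch--96]{Sch--96} C.~Schoen, \emph{Varieties dominated by product varieties}, Internat. J. Math. \textbf{7} (1996), 541--571.

\bibitem[Ste--49]{Ste--49} N.~E.~Steenrod, \emph{Cohomology invariants of mappings}, Ann. of Math. \textbf{50} (1949), 954--988.

\end{thebibliography}

\end{document}
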